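\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\s}{\mathfrak s}
\newcommand{\Ga}{\widehat\Gamma}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}

\title{Gamma conjecture II and Stokes decompositions\\for all Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
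\begin{document}
\maketitle

\begin{abstract}
We prove that, for every smooth complex Fano threefold, the Stokes
decomposition of the small quantum connection is induced through the Gamma
class by a semiorthogonal decomposition of the derived category. This holds
at every parameter and every admissible phase, and it includes the odd
cohomology. It establishes the Dubrovin type conjecture of Sanda and Shamoto
in dimension three. It also gives Dubrovin's conjecture for Fano threefolds,
and Gamma conjecture II for all $59$ families without odd cohomology. The
proof follows the Mori--Mukai classification. A rescaled limit of the quantum
connection treats blow-ups along curves. In Picard rank one, elliptic points
of Fricke groups identify the Mukai bundles as Stokes vectors. For the other
primitive threefolds we use a Hankel integral and parameter monodromy.
\end{abstract}
\noindent\textbf{Keywords.} Quantum cohomology; Gamma conjecture; Dubrovin's
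conjecture; Stokes structure; Semiorthogonal decomposition; Fano threefold.

\section{Introduction and main results}
The quantum differential equation of a Fano manifold $X$ has an irregular
singular point, near which its solutions split according to the eigenvalues
of $c_1(X)\star$. When quantum cohomology is semisimple, Dubrovin's conjecture
\cite{Dub} and Gamma conjecture II \cite{GGI} predict that the splitting comes
from a full exceptional collection. Sanda and Shamoto \cite{SS} removed the
semisimplicity hypothesis from this prediction by allowing a general
semiorthogonal decomposition; see also the discussion of Gamma conjecture III
in \cite{IriICM}. We prove their conjecture for every member of the $105$
deformation families of smooth Fano threefolds.

\subsection{The main result}
Put $K(X)=(K^0_{\rm top}(X)\oplus K^1_{\rm top}(X))\otimes\C$. For
$\tau\in H^2(X,\C)$, the Gamma framing attaches to $\alpha\in K(X)$ the flat
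section
\[
 \s(\alpha)(\tau,z)=(2\pi)^{-\dim X/2}\mathcal L(\tau,z)z^{-\mu}z^{c_1(X)}
 \bigl(\Ga_X\Ch(\alpha)\bigr).
\]
The notation is recalled in Section~\ref{sec:conv}. A phase $\phi\in\R$ is
\emph{admissible} if no difference of two distinct eigenvalues of
$C=c_1(X)\star_\tau$ is parallel to $e^{i\phi}$. For an eigenvalue $u$, let
$V_u^\phi\subset K(X)$ consist of the classes $\alpha$ such that
\[
 \|e^{u/z}\s(\alpha)\|=O(e^{\epsilon/|z|})\qquad\text{for every }\epsilon>0
\]
as $z\to0$ in some sector of opening greater than $\pi$ centered at $\phi$.
Then $K(X)=\bigoplus_uV_u^\phi$. This is the \emph{Stokes decomposition}.

The projection functors of a semiorthogonal decomposition of $D^b(X)$ are
Fourier--Mukai functors \cite{KuzBC}, so they act on topological $K$-theory.
For a component $\A$, we write $K(\A)\subset K(X)$ for the image of its
projector.

\begin{theorem}[Stokes decompositions of Fano threefolds]\label{main}
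Let $X$ be a smooth complex Fano threefold, let $\tau\in H^2(X,\C)$, and let
$\phi$ be admissible. Number the distinct eigenvalues $u_1,\dots,u_m$ of
$c_1(X)\star_\tau$ by decreasing $\im(e^{-i\phi}u)$. There is a
semiorthogonal decomposition
\[
 D^b(X)=\langle\A_1,\dots,\A_m\rangle\qquad\text{with}\qquad
 K(\A_i)=V_{u_i}^\phi\quad(1\le i\le m).
\]
For generic $\tau$, all but at most one of the $\A_i$ are equivalent to the
derived category of a point or of a smooth curve of positive genus. The
remaining component is equivalent to the orthogonal of an exceptional
collection on a primitive Fano threefold.
\end{theorem}

Here \emph{primitive} means not the blow-up of a Fano threefold along a smooth
connected curve. The conjecture of Sanda and Shamoto is the case $\tau=0$.
Their standing assumption that the connection has exponential type holds by
\cite{PS,Chen}; our proof does not use it.

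\subsection{The semisimple case and the integral structure}
\begin{corollary}[Dubrovin's conjecture and Gamma II]\label{gammaII}
For a smooth Fano threefold $X$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $H^3(X,\C)=0$.
\item The operator $c_1(X)\star_\tau$ has simple spectrum for generic
$\tau\in H^2(X,\C)$.
\item The even big quantum cohomology of $X$ is generically semisimple.
\item $D^b(X)$ has a full exceptional collection.
\end{enumerate}
When they hold, $X$ satisfies Gamma conjecture II. At each $\tau$ with simple
spectrum and each admissible phase, the normalized asymptotic basis is
$\s(E_1),\dots,\s(E_m)$ for a full exceptional collection. The Stokes matrix
is $(\chi(E_i,E_j))$, and the central connection matrix has columns
$(2\pi)^{-3/2}\Ga_X\Ch(E_i)$.
\end{corollary}

Condition (i) holds for $59$ families. The next consequence applies to all
$105$. It is the compatibility of the Gamma lattice with the Stokes structure
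proposed in \cite{KKP,Iri09}.

\begin{corollary}[Integrality]\label{integral}
In Theorem~\ref{main}, the image of $K^*_{\rm top}(X)$ in $K(X)$ is the direct
sum of its intersections with the subspaces $V^\phi_{u_i}$.
\end{corollary}

\subsection{The strategy of proof}
By mutation, it suffices to treat one generic parameter and one system of
paths from the eigenvalues to infinity. We then induct on the Picard rank.

Let $X$ be the blow-up of $Y$ along a curve $Z$. Iritani's decomposition of
its quantum connection is formal, so it does not by itself compare Stokes
data. We truncate it, restrict it to the subspace of solutions that are
smaller along a chosen ray, and rescale. The Gamma sections in this subspace
then converge to those of $Y$, or of $Z$ on the opposite ray. The growth
filtration of $X$ is constant along the degeneration and therefore equals its
limit (Proposition~\ref{limit}). No convergence of big quantum cohomology is
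needed.

On a primitive threefold, at most one eigenvalue is multiple at a generic
parameter. Its summand is determined by orthogonality once the simple summands
are known. We identify the simple summands with explicit exceptional objects.

\subsection{Related works}
Gamma conjecture II is known for projective spaces and Grassmannians
\cite{GGI}, toric Fano manifolds \cite{FZ}, quadrics \cite{HK}, del Pezzo
surfaces \cite{HKLSu} and Milnor hypersurfaces \cite{HKLSo}. The starting
point of this paper is Li's proof for the fourfold
$\PP_{Q^3}(\OO\oplus\OO(1))$ \cite{Li}. Sanda and Shamoto proved their
conjecture for complete intersections of index greater than one in projective
space \cite{SS}.

For Fano threefolds, Ciolli verified the qualitative part of Dubrovin's
conjecture for $36$ families \cite{Cio}. Golyshev established the modularity
of the regularized quantum equations in Picard rank one \cite{Gol}. He also
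compared their vanishing cycles with exceptional collections for the four
families of minimal cohomology \cite{GolMin}. Golyshev and Zagier proved Gamma
conjecture I in Picard rank one \cite{GZ}. Section~\ref{sec:rankone} builds on
these works.

The formal decomposition for blow-ups is due to Iritani \cite{IriBl,IriN}, who
raised the problem of comparing it with Orlov's decomposition \cite{IriICM}.
Shen and Shoemaker made this comparison after restricting to exceptional curve
classes \cite{ShSh}. Lemma~\ref{extremal} is a special case of their result,
with the constants that we need made explicit.

In Section~\ref{sec:higher} we first identify $\OO_X$ by an integral estimate
and then obtain line bundles by monodromy. This method comes from
\cite{GGI,GI,HKLSu,HKLSo,Li}, and curved paths are used for the same purpose
in \cite{HKLSo}. The toric models follow \cite{CCGK}.

Section~\ref{sec:conv} fixes conventions and reduces the theorem to one
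parameter. Section~\ref{sec:blowup} treats blow-ups.
Sections~\ref{sec:rankone} and \ref{sec:higher} treat the primitive
threefolds, and Section~\ref{sec:end} completes the proofs. We make no claim
about higher dimensions or about uniqueness of the subcategories $\A_i$.

\section{Gamma framing and Stokes decompositions}\label{sec:conv}
\subsection{The quantum connection}
In this section $X$ is any Fano manifold. The small quantum connection on
$H^*(X,\C)$ is
\[
 \nabla_D=\partial_D+z^{-1}D\star_\tau\quad(D\in H^2(X)),\qquad
 \nabla_{z\partial_z}=z\partial_z-z^{-1}C+\mu,
\]
where $\mu=(\deg-\dim X)/2$. The fundamental solution $\mathcal L$ is
normalized by $\mathcal L\sim e^{-\tau/z}$ at large radius. We put
$\Ch=(2\pi i)^{\deg/2}\operatorname{ch}$, and $\Ga_X$ is the product of
$\Gamma(1+x)$ over the Chern roots $x$ of $T_X$. We use the following
properties \cite{Iri09,GGI,SS}:
\begin{align}
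 \s(\alpha)(\tau-2\pi i\,c_1(L),z)&=\s(\alpha\otimes L)(\tau,z),\label{galois}\\
 z^\mu\s(\alpha)(\tau,z)&=\s(\alpha)(\tau-c_1(X)\log z,1),\label{homog}\\
 \bigl(\s(\alpha)(\tau,e^{-\pi i}z),\s(\beta)(\tau,z)\bigr)
 &=\chi(\alpha,\beta),\label{pairing}\\
 (2\pi z)^{\dim X/2}\bigl(1,\s(\alpha)(\tau,z)\bigr)
 &=\int_X\Ga_X\Ch(\alpha)J_X(\tau-c_1(X)\log z,-1).\label{scalar}
\end{align}
For odd classes we need \eqref{pairing} only up to a nonzero constant.

Let $H_u$ be the generalized eigenspace of $C$ at $u$. The classical splitting
theorem for a pole of order two \cite{Bal} gives $K(X)=\bigoplus V_u^\phi$
with $\dim V_u^\phi=\dim H_u$. We call $\tau$ \emph{generic} if the number of
distinct eigenvalues is maximal. Equivalently, this number is constant near
$\tau$.

We call an eigenvalue \emph{small} if $\dim H_u^{\rm ev}=1$, or if
$\dim H_u^{\rm ev}=2$ and $H_u^{\rm odd}\ne0$.

\begin{lemma}[Small eigenvalues do not split]\label{small}
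Every $H_u$ has nonzero even part, and $\dim H_u^{\rm ev}=1$ implies
$H_u^{\rm odd}=0$. Hence a set of eigenvalues whose total even and odd
multiplicities are those of a small eigenvalue has one element. If all
eigenvalues at $\tau$ are small, then $\tau$ is generic.
\end{lemma}
\begin{proof}
The space $H_u$ is a Frobenius superalgebra with an even unit $e$. Suppose
that $H_u^{\rm ev}=\C e$ and that $x\ne0$ is odd. Nondegeneracy gives an odd
$y$ with $x\star y=e$. Then $x=x\star x\star y=0$, a contradiction; this is
the argument of \cite{HMT}. The other assertions follow.
\end{proof}

\subsection{Growth filtrations}
Let $\theta,c\in\R$, and suppose that $\re(e^{-i\theta}u)\ne c$ for every
eigenvalue $u$. Define
\[
 F^\theta_c=\{\alpha\in K(X):\ \|\s(\alpha)\|=O(e^{-c/|z|})
 \text{ as }z\to0,\ \arg z=\theta\}.
\]
In the variable $R=1/|z|$, a flat section satisfies
$\partial_Rs=(-e^{-i\theta}C+\mu/R)s$. The equation for $e^{cR}s$ has an
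exponential dichotomy. Thus $\dim F_c^\theta$ is the total multiplicity of the
eigenvalues with $\re(e^{-i\theta}u)>c$.

We use the \emph{roughness} of exponential dichotomies \cite[Lecture 4]{Cop}.
If the coefficient matrix on a half-line is changed by a uniformly small
amount, then the space of values of the solutions of size $O(e^{-cR})$ changes
by a uniformly small amount.

\begin{lemma}\label{filtration}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $F_c^\theta$ is locally constant in $(\tau,\theta,c)$.
\item $F^{\theta-\pi}_{-c}=\{\beta:\chi(\beta,F_c^\theta)=0\}$.
\item If $|\theta-\phi|\le\pi/2$, then $F_c^\theta$ is the sum of the
$V_u^\phi$ with $\re(e^{-i\theta}u)>c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $F_c^\theta$ does not change when $c$ moves slightly. Flatness in
$\tau$ gives locally $\|s(\tau',z)\|\le e^{A|\tau-\tau'|/|z|}\|s(\tau,z)\|$
for a constant $A$. This yields an inclusion between the spaces at $\tau$ and
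$\tau'$, and their dimensions agree. By \eqref{homog}, a change of $\theta$
amounts to a change of $\tau$. This proves (i). In (ii), the constant
\eqref{pairing} tends to zero with $z$, and the dimensions are complementary.
In (iii), one inclusion holds by definition and the dimensions agree.
\end{proof}

\subsection{Paths and transport}
By Lemma~\ref{filtration}, $\chi(V^\phi_{u_j},V^\phi_{u_i})=0$ for $j>i$.
Hence the Stokes decomposition is determined by either flag
$F^{\phi\pm\pi/2}$. Suppose that $\phi$ crosses an inadmissible value
$\phi_0$. The sum of the $V_u^\phi$ over a line parallel to $e^{i\phi_0}$ does
not change. Within this sum the order is reversed, while the filtration
$F^{\phi_0}$ is preserved. The decomposition therefore changes by the mutation
associated with a half-twist.

This gives the usual description by paths \cite[Sections 2.6 and 4]{GGI},
\cite[Section 2]{SS}. A \emph{path} is an embedded arc from an eigenvalue to
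infinity which avoids the other eigenvalues and has a final direction
$\phi\in\R$. A \emph{distinguished system} consists of disjoint paths, one
from each eigenvalue, with a common final direction. Their tails are numbered
by decreasing $\im(e^{-i\phi}\lambda)$.

The braid group acts simply transitively on these systems up to isotopy, and
it acts on decompositions by mutation. So each system $(\gamma_i)$ determines
a decomposition $K(X)=\bigoplus V_{\gamma_i}$. A mutation keeps each summand
whose path it keeps, so $V_\gamma$ depends only on $\gamma$. The subspace
$V_\gamma$ is constant when $\gamma$, its final direction and the generic
parameter $\tau$ vary continuously. For a straight ray it is $V_u^\phi$.

\begin{lemma}[Reduction to one parameter]\label{transport}
Suppose that for one generic $\tau$ and one distinguished system there is a
decomposition $D^b(X)=\langle\A_1,\dots,\A_m\rangle$ with
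$K(\A_i)=V_{\gamma_i}$. Then the first assertion of Theorem~\ref{main} holds
for $X$. At every generic parameter the components are equivalent to the
$\A_i$.

The hypothesis holds if there are disjoint paths
$\gamma_1,\dots,\gamma_{m-1}$, in this order, such that
$V_{\gamma_i}=\C[E_i]$ for an exceptional collection $(E_1,\dots,E_{m-1})$.
\end{lemma}
\begin{proof}
Mutations of subcategories induce the mutations of subspaces. So the
hypothesis holds for all distinguished systems at $\tau$. It extends to all
generic parameters because they form a connected set. Given any $\tau_0$ and
an admissible $\phi$, choose a nearby generic parameter at which $\phi$ is
admissible. By Lemma~\ref{filtration}(i), the flag $F^{\phi+\pi/2}$ at
$\tau_0$ is a subflag of the flag at that parameter. We merge the
corresponding consecutive components.

For the last statement, add a path $\gamma_m$ in the last position. Its
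subspace is the left orthogonal of the $[E_i]$, which is
$K({}^\perp\langle E_1,\dots,E_{m-1}\rangle)$.
\end{proof}

\section{Blow-ups along curves}\label{sec:blowup}
Let $i:Z\to Y$ be a smooth connected curve in a smooth projective threefold,
and assume that the blow-up $\pi:X\to Y$ is Fano. Write $j:E\to X$ for the
exceptional divisor and $p:E\to Z$ for the projection. Put
\[
 \delta=c_1(N_{Z/Y}),\qquad h=-j^*E,\qquad \nu=p_*j^*.
\]
Then $h(h+\delta)=0$, and every class $S$ on $X$ equals
$\pi^*\pi_*S-j_*p^*\nu(S)$. Orlov's decomposition \cite{Orl} is
\begin{equation}\label{orlov}
 D^b(X)=\langle\pi^*D^b(Y),\,j_*p^*D^b(Z)\rangle.
\end{equation}
We use it to regard $K(Y)$ and $K(Z)$ as subspaces of $K(X)$.

\subsection{The exceptional limit}
Write $\tau=\pi^*t-E\log q$, and put $Q^\beta=e^{t\cdot\beta}$ for curve
classes $\beta$ on $Y$. At $Q=0$ only multiples of a fiber of $p$ contribute.
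The two-point virtual class of a $k$-fold fiber has dimension $k+2$ and maps
to the threefold $E\times_ZE$. Hence only $k=1$ contributes, and
\[
 E\star S=E\cup S-q\,j_*p^*\nu(S).
\]
At $q=1$ the eigenvalues of $C$ are $0$ and $-1$, with multiplicities
$\dim H^*(Y)$ and $\dim H^*(Z)$.

Let $S_\alpha(q)$ solve $q\partial_qS=E\star S$ with
$S=(1+O(q))q^E\Ga_X\Ch(\alpha)$. By \eqref{homog}, for fixed $z$ and $Q\to0$,
\begin{equation}\label{initial}
 \s(\alpha)(\pi^*t,z)=(2\pi)^{-3/2}(1+O(Q))\,
 z^{-\mu}e^{-\pi^*t}z^{\pi^*c_1(Y)}S_\alpha(1/z).
\end{equation}

\begin{lemma}[Leading constants]\label{extremal}
For $\beta\in K(Y)$ and $q\to+\infty$,
\[
 S_{\pi^*\beta}(q)=\pi^*\bigl(\Ga_Y\Ch(\beta)\bigr)+O(q^{-1}).
\]
For $\beta\in K(Z)$ and $q\to\infty$ with $\arg q=\pi$,
\[
 e^{-q}S_{j_*p^*\beta}(q)=2\pi i\,j_*p^*\bigl(q^\delta e^{-\pi i\delta}
 \Ga_Z\Ch(\beta)\bigr)+O(|q|^{-1}\log|q|).
\]
\end{lemma}
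\begin{proof}
Write $j^*S=s_0+s_1h$ with $s_0,s_1\in H^*(Z)$, so that $s_1=\nu(S)$. The
equation becomes
\[
 q\partial_qs_0=0,\qquad q\partial_qs_1=(\delta+q)s_1-s_0,\qquad
 q\partial_q\pi_*S=i_*s_1.
\]
For a power series $f$ over $H^*(Z)$ with $f(0)=1$, put
$f(E)=1-j_*((f(-h)-1)/h)$. Since $p_*g(h)=\Res_{x=0}g(x)/(x(x+\delta))$, we
have
\begin{equation}\label{push}
 \pi_*f(E)=1-i_*\Res_{x=0}\frac{f(-x)}{x^2(x+\delta)}.
\end{equation}
The normal bundle has Chern roots $\delta,0$. The blow-up formula for
characteristic classes gives
\[
 \Ga_X=\pi^*\Ga_Y\cdot G(E),\qquad
 G(x)=\frac{\Gamma(1+x)\Gamma(1-x)\Gamma(1+\delta-x)}{\Gamma(1+\delta)}.
\]
Modulo $h(h+\delta)$ one has $G(-h)=\Gamma(1+h)$.

Take $\alpha=\pi^*\beta$. Then $s_0=i^*(\Ga_Y\Ch\beta)$. The function
\[
 b(q)=q^\delta e^q\int_q^\infty e^{-x}x^{-\delta-1}dx
 =\int_0^\infty e^{-qx}(1+x)^{-\delta-1}dx
\]
satisfies $q\partial_qb=(\delta+q)b-1$. As $q\to0$, it equals
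$(1-q^\delta\Gamma(1-\delta))/\delta+o(1)$. The main term is the coefficient
of $h$ in $q^{-h}\Gamma(1+h)$. Therefore $s_1=s_0b$, which is $O(q^{-1})$ at
infinity.

The Mellin transform of $b$ is $G(-x)/(x(x+\delta))$. Consequently
\[
 \int_q^\infty b(q')\frac{dq'}{q'}
 =\Res_{x=0}\frac{q^{-x}G(-x)}{x^2(x+\delta)}+o(1)\qquad(q\to0).
\]
When we integrate the equation for $\pi_*S$ from $q$ to infinity, this residue
cancels the one in \eqref{push} for $f(x)=q^xG(x)$. Thus
$\pi_*S(\infty)=\Ga_Y\Ch\beta$, which proves the first formula.

For $\alpha=j_*p^*\beta$, the initial term restricts to
\[
 q^{-h}\,\Ga_Z\,\Gamma(1+\delta)\Gamma(1+h)(1-e^{2\pi ih})\Ch\beta.
\]
Hence $s_0=0$, and the reflection formula gives
$s_1=-2\pi i\,e^qq^\delta e^{-\pi i\delta}\Ga_Z\Ch\beta$. By the first formula
and a dimension count, $F^0_{-1/2}=K(Y)$ for the equation at $Q=0$, $q=1$. The
proof of Lemma~\ref{filtration}(ii) applies to this equation. With
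\eqref{orlov}, it shows that $S_\alpha$ decays on $\arg q=\pi$. So $\pi_*S$ is
the integral of $i_*s_1\,dq/q$ from infinity, which gives the remainder.
\end{proof}

From now on $q=1$, and we set $\theta_Y=0$ and $\theta_Z=-\pi$.

\begin{lemma}\label{coarse}
For small $Q$, one has $F^{\theta_Y}_{-1/2}=K(Y)$ and
$F^{\theta_Z}_{1/2}=K(Z)$.
\end{lemma}
\begin{proof}
The space $F=F^0_{-1/2}$ is constant for small $Q$. By \eqref{galois}, it is
invariant under line bundles from $Y$. Hence $\Ch(F)$ is invariant under
$\pi^*H^2(Y)$, and the factor $e^{-\pi^*t}$ in \eqref{initial} does not affect
the subspace $\s(F)$. Let $Q\to0$. By roughness, $F$ equals the corresponding
space at $Q=0$, which is $K(Y)$. The second equality follows from
Lemma~\ref{filtration}(ii).
\end{proof}

\subsection{The rescaled limit}
We use Iritani's theorem \cite[Theorem 5.18]{IriBl}, as recalled in
\cite[Section 2]{IriN}. Specialized to $q=1$ and zero bulk parameter on $X$,
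it provides formal parameters $\sigma_M\in H^{\rm ev}(M)[[Q]]$ for $M=Y,Z$,
and a parity-preserving isomorphism
\[
 (\Psi_Y,\Psi_Z):H^*(X)[[z,Q]]\longrightarrow(H^*(Y)\oplus H^*(Z))[[z,Q]].
\]
In the $z$ and $Q$ directions, it intertwines the connection of $X$ with the
pullbacks by $\sigma_M$ of the big quantum connections of $Y$ and $Z$. The
Novikov variable of $Z$ is $Q^{[Z]}$. At $Q=0$, the homogeneity and leading
terms in that theorem say that
\begin{equation}\label{iritani}
 \begin{aligned}
 \sigma_Y&\in H^{\ge4}(Y),& z^{\mu_Y}\Psi_Yz^{-\mu}&=\pi_*+O(z),\\
 \sigma_Z&=-1+\pi i\delta,\qquad& z^{\mu_Z}\Psi_Zz^{-\mu}&=c_0\nu+O(z),
 \end{aligned}
\end{equation}
for a constant $c_0\ne0$.

\begin{proposition}[Limit of the growth filtration]\label{limit}
Let $M$ be $Y$ or $Z$, and assume that $M$ is Fano. Let $\omega$ be an ample
rational class on $Y$ with $\omega|_M=c_1(M)$. Fix $t_0\in H^2(Y,\C)$ and put
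\[
 \tau(\epsilon)=\pi^*(t_0+\omega\log\epsilon),\qquad
 \tau_Y=t_0,\qquad\tau_Z=t_0|_Z+\pi i\delta.
\]
There is a function $\sigma^0(\eta)$, tending to $0$ for $M=Y$ and to $-1$ for
$M=Z$, with the following properties as $\eta\to0^+$.
\begin{enumerate}[label=(\roman*)]
\item For the eigenvalues $u$ at $\tau(\eta)$ near $\sigma^0$, the numbers
$(u-\sigma^0)/\eta$ converge to the spectrum of $c_1(M)\star_{\tau_M}$, with
even and odd multiplicities.
\item Let $\theta=\theta_M$ and $c'=\re(e^{-i\theta}\sigma^0)+\eta c$.
Whenever $F^\theta_c(M,\tau_M)$ is defined,
\[
 F^\theta_{c'}(X,\tau(\eta))=F^\theta_c(M,\tau_M)
 \qquad\text{for small }\eta.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Truncation.} Substitute
$Q^\beta=e^{t_0\cdot\beta}\epsilon^{\omega\cdot\beta}$. Choose $0<a\le1$ below
all positive exponents that occur. Truncate $\Psi$, $\sigma_M$ and the quantum
product of $M$ at a large order $n$ in $\epsilon$ and $z$. Let $\sigma^0$ be
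the $H^0$ component of the truncated $\sigma_M$.

The intertwining identities now hold up to $z^{-1}O(\epsilon^n+|z|^n)$. The
error in the $\epsilon$ direction vanishes at $\epsilon=0$, because every
coefficient of $\Psi|_{Q=0}$ commutes with $H^2(Y)$.

Let $\alpha\in K(M)$ and $\arg z=\theta$. By Lemma~\ref{coarse} and roughness,
the space $\s(K(M))$ is uniformly close to the corresponding generalized
eigenspace of $C|_{Q=0}$ when $\epsilon$ and $|z|$ are small. The map
$\Psi_M|_{Q=z=0}$ is an isomorphism on that eigenspace. Hence $\s(\alpha)$ is
recovered from $\Psi_M\s(\alpha)$ by a uniformly bounded linear map. It
follows that $\Psi_M\s(\alpha)$ satisfies a closed system. This system is the
pulled-back connection of $M$ with errors of the size just stated.

\emph{Rescaling.} Put $\epsilon=\eta\epsilon'$, $z=\eta z'$, and
\[
 y_\eta(\alpha)=\eta^{\mu_M}e^{\sigma^0(\epsilon)/z}\,
 \Psi_M\s(\alpha)(\tau(\epsilon),z).
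\]
The exponential removes the $H^0$ part of the connection. Consider a term in
quantum multiplication by a class in $H^{2k}(M)$, with curve class $d$ and
bulk insertions from $H^{2k_l}(M)$, $k_l\ge2$. By the dimension axiom,
conjugating it by $\eta^{\mu_M}$ and dividing by $\eta$ multiplies it by
\[
 \eta^{\,k-1+\sum_l(k_l-1)-c_1(M)\cdot d}.
\]
The last part of the exponent turns the Novikov factor
$\epsilon^{c_1(M)\cdot d}$ into $\epsilon'^{\,c_1(M)\cdot d}$. So every term
involving $H^{\ge4}(M)$ gains a factor $\eta$. The $H^2$ component of
$\sigma_M$ differs from its value at $Q=0$ by $O(\epsilon^a)$.

Let $C_M(\epsilon')$ be multiplication by $c_1(M)$ at
$\tau_M+c_1(M)\log\epsilon'$. For $n$ large we obtain, uniformly,
\begin{align}
 \epsilon'\partial_{\epsilon'}y_\eta
 &=-z'^{-1}\bigl(C_M(\epsilon')+O(\eta^a\epsilon'^a)\bigr)y_\eta
 &&(z'=e^{i\theta},\ 0<\epsilon'\le1),\label{first}\\
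 z'\partial_{z'}y_\eta
 &=\bigl(z'^{-1}(C_M(1)+O(\eta^a))-\mu_M\bigr)y_\eta
 &&(\epsilon'=1,\ 0<|z'|\le1).\label{second}
\end{align}
The same rescaling of the intertwining identity at $z=0$ proves (i).

\emph{Convergence of the framing.} Combine \eqref{initial}, \eqref{iritani}
and Lemma~\ref{extremal}. For $M=Z$, use also $c_1(Y)|_Z-\delta=c_1(Z)$. Up to
a fixed nonzero scalar, the leading term of $y_\eta(\alpha)$ as
$\epsilon'\to0$ is
\[
 z'^{-\mu_M}e^{-\tau_M}\epsilon'^{-c_1(M)}z'^{\,c_1(M)}
 \bigl(\Ga_M\Ch(\alpha)+o(1)\bigr),
\]
where $o(1)$ is independent of $\epsilon'$ and tends to zero with $\eta$.
Without this term, it is the initial condition for the Gamma section
$\s_M(\alpha)$ of $M$.

After the gauge change by $\epsilon'^{\,c_1(M)/z'}$, the coefficient of
\eqref{first} is bounded by $\epsilon'^a$ times a power of $\log\epsilon'$. It
is therefore integrable against $d\epsilon'/\epsilon'$, and it converges as
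$\eta\to0$. Gronwall's inequality shows that $y_\eta(\alpha)$ converges to a
fixed nonzero multiple of $\s_M(\alpha)(\tau_M,z')$ at $\epsilon'=1$,
$z'=e^{i\theta}$.

\emph{Conclusion.} The space $F^\theta_{c'}(X,\tau(\eta))$ lies in $K(M)$ by
Lemma~\ref{coarse}. It consists of the $\alpha$ with
$\|y_\eta(\alpha)\|=O(e^{-c/|z'|})$ at $\epsilon'=1$. Apply roughness to
\eqref{second} and use the convergence of the framing. This shows that the
space converges to $F_c^\theta(M,\tau_M)$. By (i) and
Lemma~\ref{filtration}(i), it is constant for small $\eta$. This proves (ii).
\end{proof}

\begin{theorem}[The induction step]\label{step}
Assume that $Y$ is Fano, that the first assertion of Theorem~\ref{main} holds
for $Y$, and that all eigenvalues of $Y$ are small at generic parameters. Then
$X$ has the same two properties. Its generic components are those of $Y$,
together with $D^b(Z)$ if $Z$ has positive genus, or with two exceptional
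objects if $Z\cong\PP^1$.
\end{theorem}
\begin{proof}
Choose a generic $t_0$ at which distinct eigenvalues of $Y$ have distinct real
parts. If $Z\cong\PP^1$, require the same at $\tau_Z$. Follow the curve
$\pi^*(t_0+c_1(Y)\log\eta)$. Proposition~\ref{limit} applies to $Y$. After a
reparametrization it also applies to $Z$ when $Z\cong\PP^1$.

By Lemma~\ref{small}, each limiting eigenvalue comes from a single small
eigenvalue of $X$. If $Z$ has positive genus, the eigenvalues near $-1$ have
total even multiplicity two and positive odd multiplicity. They therefore form
one small eigenvalue. In both cases the parameter is generic.

Take $\phi=-\pi/2$. The summands in $K(Y)$ are determined by $F^0$, and those
in $K(Z)$ by $F^{-\pi}$. By Lemma~\ref{coarse} and
Proposition~\ref{limit}(ii), they are the Stokes summands of $Y$, followed by
$K(Z)$ or by the Stokes summands of $\PP^1$. The latter are spanned by a full
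exceptional pair of line bundles \cite{GGI}. Insert these decompositions into
\eqref{orlov} and apply Lemma~\ref{transport}.
\end{proof}

\section{Threefolds of Picard rank one}\label{sec:rankone}
Let $c_1(X)=\iota H$, where $H$ is the ample generator. Write $V_{2N}$ for the
family of index one with $H^3=2N$, and $B_d$ for the family of index two with
$H^3=d$. All parameters are generic by \eqref{homog}, and we take $\tau=0$. We
freely translate the spectrum by a real constant, which multiplies all flat
sections by the same exponential.

Golyshev and Zagier \cite{GZ} prove Gamma conjecture I for all seventeen
families. Thus the rightmost eigenvalue $T$ is simple, and the horizontal ray
from $T$ carries the class $[\OO_X]$.

\subsection{Weighted complete intersections}
Let $X$ be $\PP^3$, $Q^3$, one of $B_1,\dots,B_4$, or one of $V_2,\dots,V_8$.
The quantum equation is hypergeometric, and the characteristic polynomial on
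$H^{\rm ev}(X)$ is $\lambda^{4-\iota}(\lambda^\iota-T^\iota)$ \cite{Gol,GZ}.
The path $\tau=-2\pi isH$ rotates the spectrum clockwise. By \eqref{galois},
the outward ray of direction $-2\pi k/\iota$ carries $[\OO(kH)]$. The
collection $\OO,\dots,\OO((\iota-1)H)$ is exceptional, so
Lemma~\ref{transport} applies. For $\PP^3$ this collection is full. For $Q^3$
its orthogonal is generated by a twisted spinor bundle.

\subsection{Modular equations and Mukai bundles}
The seven other families have the following data.
\begin{center}
\begin{tabular}{c|c|l|l}
\toprule
$X$&$N$&characteristic polynomial on $H^{\rm ev}$&$(r,c,s)$\\
\midrule
$V_{10}$&5&$\lambda^2(\lambda^2-44\lambda-16)$&$(2,1,3)$\\
$V_{12}$&6&$\lambda^2(\lambda^2-34\lambda+1)$&$(5,2,5)$\\
$V_{14}$&7&$\lambda^2(\lambda-27)(\lambda+1)$&$(2,1,4)$\\
$V_{16}$&8&$\lambda^2(\lambda^2-24\lambda+16)$&$(3,1,3)$\\
$V_{18}$&9&$\lambda^2(\lambda^2-18\lambda-27)$&$(2,1,5)$\\
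$V_{22}$&11&$\lambda(\lambda^3-20\lambda^2+56\lambda-44)$
 &$(3,1,4),\ (2,1,6),\ (3,2,15)$\\
$B_5$&5&$\lambda^4-44\lambda^2-16$&$(2,1,3)$\\
\bottomrule
\end{tabular}
\end{center}
A smooth anticanonical K3 surface $\Sigma\subset X$ has $H^2=2N$. Each triple
satisfies $rs=Nc^2+1$. For each triple there is a bundle $U$ such that
$(\OO,U)$ is an exceptional pair and $U|_\Sigma$ has Mukai vector $(r,cH,s)$.
On $V_{22}$, the sheaf $\OO$ followed by the three bundles is a full
exceptional collection. On $B_5$, the collection $(\OO,U,\OO(H),U(H))$ is full
and exceptional. For these facts see \cite{KuzH,KuzF,BKM}.

We use the following results from \cite{Gol,GZ}. For even $\alpha$, the
functions \eqref{scalar} of $t=1/z$ are the solutions of a scalar equation of
order four. Its Laplace transform has a Fuchsian right factor of order three,
whose finite singular points are the eigenvalues. The solutions of this factor
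are
\begin{equation}\label{modular}
 \varphi(\lambda)=\lambda^{-1}f(w)P(w),\qquad\lambda^\iota=\Lambda(w),
 \qquad P\in\C[w],\ \deg P\le2.
\end{equation}
Here $\Lambda=e^{-2\pi iw}+O(1)$ is a Hauptmodul for the Fricke group
$\Gamma_0^*(N)$ with real coefficients, and $\Lambda(i/\sqrt N)=T^\iota$. The
form $f=1+O(e^{2\pi iw})$ has weight two for $\Gamma_0(N)$ and is
anti-invariant under the Fricke involution. For $V_{10},\dots,V_{18}$, the
exponents at $\lambda=0$ are $0,\pm e$, with $e=\frac12,0,\frac13,0,0$
respectively.

For a triple in the table, put
\[
 P_0(w)=Nrw^2-2Ncw+s,\qquad w_0=\frac cr+\frac i{r\sqrt N}.
\]
The root $w_0$ of $P_0$ is fixed by the involution
$N^{-1/2}\bigl(\begin{smallmatrix}Nc&-s\\Nr&-Nc\end{smallmatrix}\bigr)$, which
lies in the Fricke coset.

\begin{lemma}[The path of an elliptic point]\label{elliptic}
The vertical half-line above $w_0$ maps to a path $\gamma$ from a simple
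eigenvalue $u\ne T$, with final direction $-2\pi c/(\iota r)$. If $c/r=1/2$,
this path is a straight ray. Otherwise it is isotopic to the downward ray for
$c/r<1/2$ and to the upward ray for $c/r>1/2$. The solution \eqref{modular}
with $P=P_0$ changes sign around $u$.
\end{lemma}
\begin{proof}
Under the involution, $fP_0$ is odd, while $f\cdot(w-w_0)^2$ and
$f\cdot(w-\bar w_0)^2$ are even. The stabilizer of $w_0$ has order two, since
$N\ge5$. So the local monodromy at $u$ has eigenvalues $1,1,-1$. This proves
the last assertion. It also shows that $u$ is an eigenvalue other than the
double root.

Consider the quadratic form $Nrx^2-2Ncxy+sy^2$. It takes the value $r$ at
$(c,r)$, and $r$ is prime to $N$. The points in the orbit of $w_0$ correspond
to triples whose forms are equivalent under $\mathrm{SL}_2(\Z)$. In the order
of the table, the reduced forms are
\[
 [2,2,3],\quad[2,0,3],\quad[2,2,4],\quad[3,2,3],\quad[2,2,5],
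\]
followed for $N=11$ by $[3,\pm2,4]$, $[2,2,6]$ and $[3,\mp2,4]$. In each case
$r$ is the least value prime to $N$ represented by the form. Hence $w_0$ has
maximal imaginary part in its orbit, and it is not equivalent to $i/\sqrt N$.
Thus $u\ne T$, and the open half-line above $w_0$ lies strictly above all
isometric circles.

Now use $\Lambda(-\bar w)=\overline{\Lambda(w)}$. If $c/r=1/2$, then $\Lambda$
is real and unramified on the open half-line, so $\gamma$ is a straight ray.
If $c/r<1/2$, the open half-line and its mirror image lie in the interior of
the Ford domain, where $\Lambda$ is injective. So $\Lambda$ is not real there,
and $\gamma$ lies in the lower half-plane.

For $N\le9$ this half-plane contains no eigenvalue. For $N=11$ it contains
exactly one. That eigenvalue is $u$, because the two mirror points of rank
three are inequivalent and hence have nonreal images. Therefore $\gamma$ is
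isotopic to the downward ray. The case $c/r>1/2$ follows by reflection.
\end{proof}

\begin{proposition}[Mukai bundles are Stokes vectors]\label{mukai}
For the path in Lemma~\ref{elliptic}, $V_\gamma=\C[U]$.
\end{proposition}
\begin{proof}
Let $\varphi$ be the solution with $P=P_0$. Let $\psi(t)$ be half the integral
of $\varphi(\lambda)e^{-\lambda t}d\lambda$ over a loop around $\gamma$. Since
$\varphi$ changes sign, the two tails of the loop contribute equally.
Integration by parts shows that $\psi$ solves the scalar quantum equation. So
$\psi$ is the function \eqref{scalar} of a unique even class $\alpha$.

Deform $\gamma$ to the straight ray and rotate it slightly in both directions.
This gives $e^{ut}\psi(t)=O(e^{\epsilon|t|})$ on a sector wider than $\pi$.
The unit is cyclic in $H^{\rm ev}(X)$, so the derivatives of $\psi$ recover
$\s(\alpha)$. Hence $\alpha\in V_\gamma$.

As $t\to0$, one has
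\[
 -t\psi'(t)=\int_Xc_1\,t^{-c_1}\Ga_X\Ch(\alpha)+o(1),\qquad c_1=c_1(X).
\]
On the tail of $\gamma$, the function $\lambda\varphi$ is asymptotic to
$P_0(w)$ with $\lambda^\iota=e^{-2\pi iw}$. Compare the two expressions using
$\int_0^\infty\lambda^xte^{-\lambda t}d\lambda=\Gamma(1+x)t^{-x}$. With a
suitable orientation of the loop, we get
\[
 P_0(w)=\int_X\frac{c_1\,e^{-2\pi iwH}}{\Gamma(1+c_1)}\Ga_X\Ch(\alpha)
 =(2\pi i)^2\int_\Sigma e^{-wH}v(\alpha|_\Sigma).
\]
Here $v$ is the Mukai vector, and we used
$\Ga_\Sigma=1+(2\pi i)^2[\mathrm{pt}]$. Therefore
$(2\pi i)^2v(\alpha|_\Sigma)=(r,cH,s)$.

The kernel of restriction to $\Sigma$ on even classes is spanned by a point.
So $(2\pi i)^2\alpha=[U]+x[\OO_{\rm pt}]$ for some $x\in\C$. The path $\gamma$
is disjoint from the horizontal ray at $T$ and comes after it. Hence
$\chi(\alpha,\OO)=0$. Since $\chi(U,\OO)=0$ and $\chi(\OO_{\rm pt},\OO)=-1$,
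we conclude that $x=0$.
\end{proof}

For $V_{10},\dots,V_{18}$, apply Lemma~\ref{transport} to the pair $(\OO,U)$.
For $V_{22}$, we have four disjoint rays with directions
$0,-\pi/2,-\pi,-3\pi/2$, and they carry the full collection in its order. For
$B_5$, the rays with directions $0$ and $-\pi/2$ carry $\OO$ and $U$. By
\eqref{galois}, the opposite rays carry $\OO(H)$ and $U(H)$. The hypothesis of
Lemma~\ref{transport} therefore holds for every Fano threefold of Picard rank
one.

\section{Primitive threefolds of higher Picard rank}\label{sec:higher}
\subsection{Models and spectrum}
There are thirteen primitive families of Picard rank at least two \cite{MM}.
In each family, some member is a toric Fano manifold $P$, a divisor of class
$W$ in such a $P$, or a double cover of $P$ branched in $|2W|$ \cite{MM,CCGK}.
The table lists the toric divisor classes $D_i$ of $P$ in a nef basis
$a,b,c$. The last three columns are explained below.
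\begin{center}\small
\begin{tabular}{l|l|l|c|c|l}
\toprule
family&$D_i$&type and $W$&$k$&$B$&equation for $y=b/a$\\
\midrule
2-2&$a,a,b,b,b$&cover, $a+2b$&1&$\PP^2$&$q_ay^3=4q_b(1+2y)$\\
2-6&$a,a,a,b,b,b$&divisor, $2a+2b$&1&$\PP^2$&$q_ay^3=q_b$\\
2-8&$a,a-b,b,b,b$&cover, $a+b$&1&$\PP^2$&$q_ay^3=q_b(1-y)^2$\\
2-18&$a,a,a,b,b$&cover, $a+b$&2&$\PP^1$&$q_ay^4=4q_b^2(1+y)$\\
2-24&$a,a,a,b,b,b$&divisor, $a+2b$&2&$\PP^2$&$q_ay^6=q_b^2(1+2y)^3$\\
2-32&$a,a,a,b,b,b$&divisor, $a+b$&2&$\PP^2$&$q_ay^3=q_b$\\
2-34, 35, 36&$a,a-eb,b,b,b$&toric, $e=0,1,2$&2&$\PP^2$&\\
3-27, 31&$a,a-e(b+c),b,b,c,c$&toric, $e=0,1$&2&$(\PP^1)^2$&\\
3-1&$a,a,b,b,c,c$&cover, $a+b+c$&1&$(\PP^1)^2$&$q_ay^2=q_b$\\
3-2&$a,a,a-b-c,b,b,c,c$&divisor, $2a+b$&2&$\PP^1$&see \eqref{cubic}\\
\bottomrule
\end{tabular}
\end{center}
Put $W=0$ in the toric cases. Then $c_1(X)=\sum D_i-W$ and $H^2(X)=H^2(P)$ in
all cases.

In each family other than 3-2, every member is a fibration in conics or
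quadric surfaces over $B$. The classes other than $a$ come from $B$, and
$c_1(X)\equiv ka$ modulo these classes. Hence the line bundles
\begin{equation}\label{bundles}
 \OO(j_aa+j_bb+j_cc),\qquad0\le j_a<k,\quad0\le j_b<n_b,\quad0\le j_c<n_c,
\end{equation}
form an exceptional collection in lexicographic order. Here
$B=\PP^{n_b-1}\times\PP^{n_c-1}$, and $c$ is omitted if $B$ has one factor.
For the $\PP^1$-bundles this collection is full \cite{Orl}. The subspaces
$V_\gamma$ are deformation invariant, so we may compute them on the model.

Write $J_P=\sum_dJ_d$, and put $\tau=a\log q_a+b\log q_b+c\log q_c$. Define
$I_X=\sum_dm_dJ_d$, where
\[
 m_d=\prod_{l=1}^{W\cdot d}(W+lz)\quad\text{for a divisor},\qquad
 m_d=\frac{\prod_{l=1}^{2W\cdot d}(2W+lz)}{\prod_{l=1}^{W\cdot d}(W+lz)}
 \quad\text{for a cover},
\]
and $m_d=1$ if $X=P$. Givental's mirror theorem \cite{Giv} gives
$I_X=e^{g/z}J_X$ for a function $g(\tau)$ of degree one. For 3-2 the argument
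of $J_X$ is $\tau+(a-b-c)\log(1+q_b)$, and we keep $q_b$ small.

For a cover, we apply that theorem to $X\in|2\xi|$ in
$\PP_P(\OO\oplus\OO(W))$, where $\xi|_X=W$. The sum over the fiber degree is a
binomial series in the fiber variable $r$. It gives
$(1-4r)^{-1/2}I_X(\tau+W\log\frac r{1-4r})$, so the formula above follows.

We translate the spectrum by $g$. Put $\kappa=4$ for a cover and $\kappa=1$
otherwise. The recursions for the coefficients of $I_X$ give the relations
\begin{equation}\label{horn}
 \prod_{D_i\cdot d>0}D_i^{D_i\cdot d}
 =q^d(\kappa W)^{W\cdot d}\prod_{D_i\cdot d<0}D_i^{-D_i\cdot d},
\end{equation}
where $d$ runs through the basis dual to $a,b,c$. We now regard $a,b,c$ as
coordinates of a point $\mathbf p$. By hard Lefschetz, divisors generate
$H^{\rm ev}(X)$. By the grading, they also generate its small quantum ring.
This ring is therefore a quotient of the ring defined by \eqref{horn}. In
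particular, every eigenvalue is the value $u=c_1(X)(\mathbf p)$ at a solution
$\mathbf p$.

\begin{lemma}[Nested polygons]\label{polygons}
Exclude the family 3-2, and take $q_a=1\gg q_b\gg q_c>0$. Then \eqref{horn}
has exactly $kn_bn_c$ nonzero solutions, all reduced. Their values form $k$
small clusters around a regular $k$-gon centered at zero. Each cluster
consists of $n_b$ smaller clusters around an approximately regular $n_b$-gon,
and each of these is an approximately regular $n_c$-gon. The rightmost value
$T$ comes from a solution with all $D_i(\mathbf p)>0$.
\end{lemma}
\begin{proof}
In the nontoric cases, a nonzero solution has $a\ne0$ and $W\ne0$. Eliminating
$a$ gives the equation in the table. The ratio $y$ determines the solution,
except for the sign of $a$ in 2-32 and the sign of $c/a$ in 3-1. In the toric
cases, \eqref{horn} is Batyrev's presentation of quantum cohomology, which has
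rank $2n_bn_c$. So there are at most $kn_bn_c$ nonzero solutions.

Put $x_b=q_b^{1/n_b}$ and $x_c=q_c^{1/n_c}$. At $x=0$ we have $b=c=0$, and
$a^k$ is a positive multiple of $q_a$. Take the positive root. After
extracting roots in the equations for $b$ and $c$, the implicit function
theorem gives a holomorphic solution with $b=\gamma_bx_b(1+O(x))$ and
$c=\gamma_cx_c(1+O(x))$, where $\gamma_b,\gamma_c>0$.

The value $u$ is a critical value of
\[
 \sum_iD_i(1-\log D_i)-W(1-\log\kappa W)+\tau(\mathbf p).
\]
Hence $q_b\partial u/\partial q_b=b$ and $q_c\partial u/\partial q_c=c$. So
$u$ is holomorphic in $x$, with $u(0)>0$ and positive first derivatives at
zero. The other choices of roots give all $kn_bn_c$ solutions, in the stated
configuration.
\end{proof}

\subsection{The section of the structure sheaf}
\begin{proposition}[Decay estimate]\label{decay}
In any of the thirteen families, let the parameters be positive, with $q_b$
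small for 3-2. Suppose that $\mathbf p$ solves \eqref{horn} and that all
$D_i(\mathbf p)>0$. Put $T=c_1(X)(\mathbf p)$. Then
$\|\s(\OO)\|=O(e^{-(T-\epsilon)/z})$ as $z\to0^+$, for every $\epsilon>0$.
\end{proposition}
\begin{proof}
Let $v_i$ be the ray generators of $P$. For $\tau=\sum D_i\log y_i$ with
$|\arg y_i|<\pi/2$, Iritani's formula \cite[Theorem 4.14]{Iri09} is
\begin{equation}\label{toricintegral}
 Z_P(\tau):=\int_P\Ga_PJ_P(\tau,-1)
 =\int_{\R_{>0}^{\dim P}}\exp\Bigl(-\sum_iy_ix^{v_i}\Bigr)\,d\log x.
\end{equation}
From the table, there is a set $I$ of indices with $\sum_{i\in I}D_i=W$ such
that the remaining $D_i$ span $H^2(P,\R)$. For real $e$ put
\[
 \Phi_e(\tau)=\sum_d\int_P
 \frac{\Ga_PJ_d(\tau+W\log\kappa,-1)}{\Gamma(W-W\cdot d+e)}.
\]
For a divisor, $\Ga_X=\Ga_P/\Gamma(1+W)$, and
$\int_X\Ga_XI_X(\tau,-1)=\Phi_0$. For a cover,
$\Ga_X=\Ga_P\Gamma(1+W)/\Gamma(1+2W)$, and the duplication formula shows that
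this integral is $2\sqrt\pi\,\Phi_{1/2}$. Since
$\Phi_e=(e-\partial_W)\Phi_{e+1}$, it suffices to estimate $\Phi_e$ for
$e\ge2$ on a complex neighborhood of the parameter.

Hankel's formula for $1/\Gamma$ gives
\begin{equation}\label{hankel}
 \Phi_e(\tau)=\frac1{2\pi i}\int\exp(\zeta)\,\zeta^{-e}
 Z_P(\tau+W\log\kappa\zeta)\,d\zeta,
\end{equation}
on a contour ending in the directions $\pm(\pi/2+\epsilon_0)$. To justify
termwise integration, put $l=c_1(P)\cdot d$. The factorials in $J_d$ give a
bound $A^l|q^d|/l!$. Moreover $W\cdot d<l$ on each basis vector, except the
one dual to $b$ in 3-2, where equality holds. So the series of absolute values
is $O(\exp(\epsilon_1|\zeta|))$ with $\epsilon_1$ as small as we like, provided
$q_b$ is small in that one case.

For small $\epsilon_0$, the function $Z_P$ in \eqref{hankel} is bounded on
$|\zeta|\ge1$, $|\arg\zeta|\le\pi/2+\epsilon_0$. Indeed, a small part of the
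phase of $\zeta$ can be moved to the $y_i$ with $i\notin I$, and then
\eqref{toricintegral} applies. For $e\ge2$ we may therefore move the contour
to any vertical line in $\re\zeta\ge1$.

Evaluate \eqref{hankel} at $\tau+\sum_{i\notin I}\xi_iD_i-c_1(X)\log z$, with
small complex $\xi_i$, and use the line $\re\zeta=W(\mathbf p)/z$. By
\eqref{horn}, we can take
\[
 y_i=\exp(\xi_i)D_i(\mathbf p)/z\quad(i\notin I),\qquad
 y_i=\zeta D_i(\mathbf p)/W(\mathbf p)\quad(i\in I).
\]
Then $\re y_i\ge(1-O(\xi))D_i(\mathbf p)/z$. Since $\sum D_i(\mathbf p)v_i=0$,
the proper convex function $\sum D_i(\mathbf p)x^{v_i}$ of $\log x$ has its
minimum at $x=1$. The minimum is $T+W(\mathbf p)$. As
$|\exp\zeta|=\exp(W(\mathbf p)/z)$, we obtain
$\Phi_e=O(\exp(-(T-\epsilon)/z))$ for small $\xi$. If $X=P$, the same bound
follows directly from \eqref{toricintegral}.

Cauchy's estimates give this bound for all parameter derivatives. By
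\eqref{scalar}, it holds for $(1,\s(\OO))$ and its derivatives. These recover
$\s(\OO)$, because divisors generate the even quantum ring.
\end{proof}

\subsection{Line bundles and the family 3-2}
\begin{proposition}\label{primitive}
The hypothesis of Lemma~\ref{transport} holds for all thirteen families. At a
generic parameter at most one eigenvalue is multiple.
\end{proposition}
\begin{proof}
First exclude 3-2 and use the parameter of Lemma~\ref{polygons}. The values of
the solutions are distinct near this parameter, so it is generic. By
Proposition~\ref{decay}, some eigenvalue has real part at least $T$. Hence $T$
is an eigenvalue. It is simple by reducedness and Lemma~\ref{small}. By
Lemma~\ref{filtration}(iii), its horizontal ray carries $[\OO]$.

We work outwards through the nested polygons. Consider a level with $n$
clusters, and let $L$ be the corresponding line bundle $\OO(c)$, $\OO(b)$ or
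$\OO(a)$. Suppose that the points of the rightmost cluster have disjoint paths
leaving it to the right, with classes $[E_i]$. Follow $\tau-2\pi is\,c_1(L)$
for $0\le s\le j<n$. The polygon turns clockwise through $2\pi j/n$. All other
eigenvalues stay away from its vertices and from the horizontal tails.

The paths are dragged to paths that leave the $j$th cluster radially, return
counterclockwise along an arc outside the polygon, and then run to the right.
By continuity their starting points are eigenvalues. By \eqref{galois} their
classes are $[E_i\otimes L^j]$. Choose the radii of the arcs to increase with
$j$. Then all these paths are disjoint and are ordered by $j$.

After the last level we have disjoint paths carrying the collection
\eqref{bundles}, in its order. The only other possible eigenvalue is zero, so
Lemma~\ref{transport} applies.

For 3-2, the toric variety $P$ is the blow-up of the $\PP^3$-bundle over
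$\PP^1$ with weights $a,a,a-b,a-b,b,b$. The center is the surface
$\PP^1\times\PP^1$ on which the coordinates of weight $a-b$ vanish. So $X$ is
the blow-up of a quadric surface fibration $Y\to\PP^1$ of class $2a+b$, along
a curve $Z\cong\PP^1$ of class $2a+b$ in that surface. We have $E=a-b-c$ and
$\deg\delta=-2$. The bundles $\OO,\OO(b),\OO(a),\OO(a+b)$ form an exceptional
collection on $Y$.

The equations \eqref{horn} are $a^2E=q_aW^2$, $b^2=q_bWE$ and $c^2=q_cE$, and
$u=a+c$. If $W=0$, then $u=0$ or $u=-q_c$. Otherwise
\[
 E=q_a(2+y)^2,\qquad c=\pm\sqrt{q_aq_c}\,(2+y),\qquad a=q_aq_b(2+y)^3/y^2,
\]
where
\begin{equation}\label{cubic}
 y^2\bigl(\pm\sqrt{q_c}+\sqrt{q_a}\,(2+y)\bigr)
 =q_b\sqrt{q_a}\,(2+y)^2(1-y).
\end{equation}

Follow the curve of Proposition~\ref{limit} for $M=Z$, with $t_0=0$ and
$\omega$ proportional to $a+b$. On this curve the parameters are positive,
$q_a,q_b\to0$ and $q_c\to1$. For each sign, one root of \eqref{cubic} tends to
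infinity and has $u\to-1$. The other four roots tend to zero.

For these four roots, $u/\sqrt{q_a}$ is holomorphic in $\sqrt{q_a}$ and
$x=(q_b\sqrt{q_a})^{1/2}$. On the positive branch its value at the origin is
$4\sqrt{q_c}$, and its $x$-derivative is positive. So they form nested
polygons with $k=n_b=2$, far from $-1$. The rightmost one has all
$D_i(\mathbf p)>0$. The preceding argument applies, with the loops perturbed
into the generic locus if necessary. It gives disjoint paths carrying
$\OO,\OO(b),\OO(a),\OO(a+b)$.

By Proposition~\ref{limit}, there are two simple eigenvalues near $-1$. Their
real parts are distinct because $\deg\delta$ is even. Their downward rays
carry the images under $j_*p^*$ of a full exceptional pair on $\PP^1$. Bend
the four earlier paths clockwise to the direction $-\pi/2$. They then precede
these two rays, and the six objects form an exceptional collection by
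\eqref{orlov}. The remaining eigenvalue is zero. It has even multiplicity two
and contains $H^3(X)\ne0$, so the parameter is generic by Lemma~\ref{small}.
\end{proof}

\section{Completion of the proofs}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{main}]
Sections~\ref{sec:rankone} and \ref{sec:higher} prove the theorem for all
primitive threefolds. In each of them the multiple eigenvalue, if present,
contains all of $H^3(X)$, and then $H^3(X)\ne0$. Its even multiplicity is two,
except for
\[
 V_2,\ V_4,\ V_6,\ V_8,\qquad\text{2-2},\ \text{2-6},\ \text{2-8},\
 \text{3-1}.
\]
So all generic eigenvalues are small outside these eight families.

No member of these eight families has a Fano blow-up along a curve. For the
first four, the classification \cite{MM} shows that a threefold of Picard rank
one with such a blow-up has index at least two. The other four have
$h^{1,2}=20,9,9,8$. This number cannot decrease under a blow-up, whereas it is
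at most $8$ in Picard rank three and at most $1$ in higher rank.

Every Fano threefold is obtained from a primitive one by successive blow-ups
along smooth connected curves, with all intermediate threefolds Fano.
Theorem~\ref{step} applies at each step. It also gives the stated description
of the components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gammaII}]
Condition (ii) implies (iii). Condition (iii) implies (i) by \cite{HMT}, and
(iv) implies (i) by additivity of Hochschild homology.

Assume (i). Then all centers in the preceding proof are rational. The
primitive threefold is $\PP^3$, $Q^3$, $B_5$, $V_{22}$, or a $\PP^1$-bundle.
In these cases we found a simple spectrum and a full exceptional collection
that realizes the Stokes decomposition. Theorem~\ref{step} and
Lemma~\ref{transport} preserve both properties. This proves (ii) and (iv).

Each $\s(E_i)$ is now a multiple of the normalized asymptotic solution at
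$u_i$. Both have self-pairing one in \eqref{pairing}, so the multiple is
$\pm1$. A shift of $E_i$ fixes the sign. The two matrices are then given by
\eqref{pairing} and by the definition of $\s$. Big quantum cohomology
converges near a semisimple point \cite{Cot}, and the validity of Gamma
conjecture II does not depend on the semisimple point
\cite[Remark 4.6.3]{GGI}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{integral}]
The projectors onto the $K(\A_i)$ are induced by Fourier--Mukai kernels. They
therefore preserve the integral lattice, and their sum is the identity.
\end{proof}

\end{document}
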